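\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Q}{\mathbf Q}\newcommand{\Z}{\mathbf Z}\newcommand{\F}{\mathbf F}
\newcommand{\T}{\mathbf T}\newcommand{\ns}{\mathrm{ns}}
\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\disc}{disc}

\begin{document}

\title[Non-split Cartan curves over arbitrary number fields]{Mordell--Weil ranks of non-split Cartan Jacobians and quadratic Chabauty over arbitrary number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Quadratic Chabauty over a number field $F$ requires a bound for a Mordell--Weil rank over $F$. For modular curves such bounds usually come from $L$-functions, which are out of reach for general $F$. We prove that for every number field $F$ and every sufficiently large prime $N$, the Jacobian of $X_{\ns}^+(N)$ has a factor $A$ of dimension $\gg N/\log\log N$ with $\rk A(F)\le(r_1+r_2)\dim A$. The proof is an Eisenstein descent at $N$, which compares $A(F)$ with $K_5(F)$.

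Together with a result on $\ell$-adic towers, this shows that, over any number field, quadratic Chabauty applied at most $[F:\Q]$ times cuts out a finite set on $X_{\ns}^+(n)$ for all but finitely many prime powers $n$. Over a CM field, we deduce that the non-real points of $X_{\ns}^+(N)$ are effectively computable for large $N$.
\end{abstract}
\maketitle

\section{Introduction}

Mazur's Program B \cite{MazB} asks for the rational points of all modular curves over a given number field. The hardest cases are the non-split Cartan curves $X_{\ns}^+(n)$. Over $\Q$, quadratic Chabauty \cite{BD} has settled several of them, including those of level $13$ \cite{BDMTV}, $23$ \cite{HLLMP} and $121$ \cite{Jas}. To settle level $27$, Balakrishnan, Betts, Hast, Jha and M\"uller \cite{BBHJM} combined the method with restriction of scalars from a number field. For a curve of genus $g$ over a field $F$ of degree $d$ and signature $(r_1,r_2)$, they propose to use it when the rank $r$ and the Picard number $r_{\mathrm{NS}}$ of the Jacobian satisfy
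\begin{equation}\label{ineq}
r\le d(g-1)+(r_{\mathrm{NS}}-1)(r_2+1).
\end{equation}

Two things stand in the way of a general theorem. The first is the rank. Dogra and Le Fourn \cite{DLF} proved that quadratic Chabauty gives a finite set on $X_{\ns}^+(N)$ over $\Q$, using the non-vanishing of derivatives of $L$-functions. For a general field $F$, even the analytic continuation of the relevant $L$-functions is unknown. The second is that, after restriction of scalars, an inequality such as \eqref{ineq} does not by itself imply finiteness: the equations may vanish along a subvariety that carries too much of the rank \cite{Sik,Dog}. Zehavi \cite{Zeh} has recently proved that Chabauty--Kim sets of curves over $\Q$ are finite in large depth. This does not address depth two, where the computations above take place.

We overcome both difficulties for non-split Cartan curves of large level, over every number field. Recall that the groups $K_{2m-2}(O_F)$ are finite for $m\ge2$ \cite{Bor}.

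\begin{theorem}\label{T:rank}
Let $m\ge2$ and let $N\ge2m+3$ be prime. There is a $\Q$-simple factor $A=A_{N,m}$ of $J_0(N^2)$, which for odd $m$ is a factor of the Jacobian of $X_{\ns}^+(N)$, such that
\[
\dim A\ge\tfrac12\,\varphi\bigl((N+1)/\gcd(m,N+1)\bigr)
\]
and, for every number field $F$ with $N\nmid\disc(F)\cdot\#K_{2m-2}(O_F)$,
\[
\rk A(F)\le\begin{cases}(r_1+r_2)\dim A&\text{if $m$ is odd},\\ r_2\dim A&\text{if $m$ is even}.\end{cases}
\]
\end{theorem}

Thus $A_{N,3}$ satisfies \eqref{ineq} for all large $N$. If $F$ is totally real, then $A_{N,2}(F)$ is finite for all large $N$.

The bound is Galois-equivariant, and this deals with the second difficulty. Let $X=X_{\ns}^+(n)$. In \S\ref{S:heights} we attach a quadratic Chabauty set $Y(\Q_p)_2\supseteq Y(\Q)$ to each geometrically irreducible closed $\Q$-subvariety $Y$ of $\Res_{F/\Q}X$. For $Y=\Res_{F/\Q}X$ this is the usual set $X(F\otimes\Q_p)_2$ defined by cyclotomic heights.

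\begin{theorem}\label{T:QC}
Let $F$ be a number field of degree $d$ with Galois closure $\widetilde F$. Let $N\ge11$ be a prime with
\[
N\nmid[\widetilde F:\Q]\cdot\disc(F)\cdot\#K_4(O_{\widetilde F})\quad\text{and}\quad\dim A_{N,3}\ge d^2+d,
\]
as holds for all large $N$. Let $X=X_{\ns}^+(N^k)$ with $k\ge1$, and let $p$ be any prime. Then $Y(\Q_p)_2$ is not Zariski dense in $Y$, for every $Y$ as above of positive dimension.
\end{theorem}

So at most $d$ rounds of quadratic Chabauty produce a finite set containing $X(F)$. For the field $F=\Q(\zeta_3)$ of \cite{BBHJM}, the group $K_4(O_F)$ has no $N$-torsion for $N\ge5$ \cite{DGG}, and the hypotheses hold for every prime $N>89$. The remaining primes are covered by the next result, where one round suffices.

\begin{theorem}\label{T:tower}
For every number field $F$ and every prime $\ell$, the set $X_{\ns}^+(\ell^k)(F\otimes\Q_\ell)_2$ is finite for all sufficiently large $k$.
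\end{theorem}

For fixed $F$, Theorems~\ref{T:QC} and~\ref{T:tower} cover all but finitely many prime powers, and every $X_{\ns}^+(n)$ with $n$ large maps onto one of the curves covered. Over CM fields we also obtain an effective statement about the points themselves.

\begin{theorem}\label{T:CM}
Let $F$ be a CM field with maximal totally real subfield $F^+$. Let $N\ge11$ be a prime with $N\nmid\disc(F)\cdot\#K_4(O_F)$ and $\dim A_{N,3}\ge59$. Then $X_{\ns}^+(N)(F)\setminus X_{\ns}^+(N)(F^+)$ is effectively computable.
\end{theorem}

These results are unconditional. They do not answer Serre's uniformity question; see \S\ref{S:limits}.

Section~\ref{S:crit} reduces the statements on quadratic Chabauty to statements on Mordell--Weil groups. Section~\ref{S:MW} proves the latter and deduces the theorems. The appendix contains a geometric lemma needed for Theorem~\ref{T:CM}.

\section{Finiteness criteria over number fields}\label{S:crit}

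\subsection{Notation}
\begin{itemize}
\item $F$: a number field of degree $d$.
\item $p$: any prime. We write $C=\mathbf C_p$.
\item $X=X_{\ns}^+(n)$: here $n$ is a power of a prime $\ell$, and the genus is at least $2$. The level structure is the reduction modulo $n$ of the group $H$ generated by $\Z_{\ell^2}^\times$ and conjugation, acting on the unramified quadratic ring $\Z_{\ell^2}$.
\item $J$: the Jacobian of $X$. It has good reduction away from $\ell$. It is $\Q$-isogenous to a product of pairwise non-isogenous simple factors, attached to newforms of weight $2$ and trivial character \cite{Chen,DLM}.
\item $\iota\colon X\to J$: the map $x\mapsto[(\deg D)x-D]$, where $D$ is the sum of the cusps.
\item $\T=\End_\Q(J)\otimes\Q$: a product of totally real fields, generated by the Hecke operators $T_q$ for primes $q\ne\ell$. The kernel of the trace is $\T^0$.
\item $e_\sigma\in\T\otimes C$: the idempotent of a homomorphism $\sigma\colon\T\to C$.
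\item $\omega_\sigma$: a non-zero regular differential on $X_C$ in the $\sigma$-eigenspace. Its primitive $u_\sigma$ is the corresponding coordinate of $\log\circ\,\iota$.
\item $M=J(F)\otimes C$, with its logarithm $\log\colon M\to\Lie(\Res_{F/\Q}J)\otimes C$.
\item $z_1,\dots,z_d\in X(C)$: the images of $z\in X(F\otimes\Q_p)$ under the embeddings $F\to C$.
\end{itemize}

\subsection{Heights and quadratic Chabauty sets}\label{S:heights}
We use the heights of Besser, M\"uller and Srinivasan \cite{BMS}, which allow bad reduction at $p$. Take the cyclotomic character and a $\T$-stable splitting of the Hodge filtration on $H^1_{\mathrm{dR}}(J/\Q_p)$. Then $\T$ is self-adjoint for the resulting pairing $\langle\ ,\ \rangle$ on $M$, and $\langle a,c\rangle=\langle\Tr_{F/\Q}a,c\rangle_\Q$ for $c\in J(\Q)$.

Let $\mathcal P$ be the Poincar\'e bundle. For $\alpha\in\T^0$, the class $\iota^*(1,\alpha)^*\mathcal P$ has degree zero. So there is a unique $c_\alpha\in J(\Q)\otimes\Q$, the Chow--Heegner point, such that $(1,\alpha)^*\mathcal P\otimes\mathcal P_{c_\alpha}$ pulls back to zero in $\mathrm{Pic}(X)\otimes\Q$. The height attached to this bundle is
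\[
h_\alpha(a)=\langle a,\alpha a+c_\alpha\rangle .
\]
We need two properties of its local decomposition \cite[Sections 2--5 and 7]{BMS}.
\begin{enumerate}
\item There are locally analytic functions $\lambda_\alpha$ on $X(\overline\Q_p)$, linear in $\alpha$, and a finite set $\Upsilon$ of linear forms on $\T^0$, such that for $x\in X(F)$ the form $\alpha\mapsto h_\alpha(\iota x)-\sum_i\lambda_\alpha(x_i)$ lies in $\Upsilon$.
\item The function $\lambda_\alpha$ is a double integral:
\begin{equation}\label{dlambda}
d\lambda_\alpha=\sum_\sigma\sigma(\alpha)\,v_\sigma\,\omega_\sigma+\xi_\alpha .
\end{equation}
Here $\xi_\alpha$ is a rational differential, and $v_\sigma$ is a primitive of a differential $\eta_\sigma$ of the second kind. The classes of $\omega_\sigma,\eta_\sigma$ form a basis of $e_\sigma H^1_{\mathrm{dR}}(X_C)$.
\end{enumerate}
We extend everything linearly to $\alpha\in\T^0\otimes C$. For an affine subspace $\Lambda\subseteq M$, let $S(\Lambda)$ be the set of $z\in X(F\otimes\Q_p)$ for which there are $a\in\Lambda$ and $\upsilon\in\Upsilon$ with
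\begin{equation}\label{QC}
\log\iota(z)=\log a,\qquad\sum_i\lambda_\alpha(z_i)+\upsilon(\alpha)=h_\alpha(a)\quad\text{for all }\alpha\in\T^0.
\end{equation}
Put $X(F\otimes\Q_p)_2=S(M)$. Using further id\`ele class characters, as in \cite{BBHJM}, can only make this set smaller.

Let $Y\subseteq\Res_{F/\Q}X$ be a geometrically irreducible closed $\Q$-subvariety. The differences of points of $\iota(Y)$ generate an abelian subvariety $B_Y\subseteq\Res_{F/\Q}J$, and $\iota(Y)$ lies in a single coset of $B_Y$. Let $\Lambda_Y\subseteq M$ be the affine span of the rational points of this coset. It is either empty or a translate of $B_Y(\Q)\otimes C$. We define
\[
Y(\Q_p)_2=Y(\Q_p)\cap S(\Lambda_Y)\supseteq Y(\Q).
\]
If this set is not Zariski dense, then $Y(\Q)$ lies in the largest closed $\Q$-subscheme of its closure. Replacing components that are not geometrically irreducible by their singular loci, as often as necessary, we get finitely many subvarieties of smaller dimension on which the construction can be repeated. This is what we call a round of quadratic Chabauty.

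\subsection{Chow--Heegner points}
The point $c_\alpha$ can involve factors of $J$ whose rank over $F$ we do not control. The next lemma, which follows the idea of \cite[Section 4]{DLF}, shows that this does no harm.

\begin{lemma}\label{L:CH}
For $\alpha\in\T^0$, the linear form $a\mapsto\langle a,c_\alpha\rangle$ on $M$ factors through $\log$.
\end{lemma}

\begin{proof}
The algebra $\T$ is spanned by the correspondences $Z$ of cyclic isogenies of degree prime to $n$, including the diagonal. The class $\iota^*(1,Z)^*\mathcal P$ is a rational combination of a cuspidal divisor and the restriction of $Z$ to the diagonal. If $Z$ is not the diagonal, this restriction is supported on cusps and CM points. If $Z$ is the diagonal, it is the class of $-\mathrm{div}(dj)$, which has the same property. Hence $c_\alpha$ is a rational combination of traces to $\Q$ of points $\iota(y)$, with $y$ a cusp or a CM point. The cusps contribute torsion, by Manin--Drinfeld.

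Suppose that $e_\sigma c_\alpha\ne0$. Let $A$ be the simple factor of $J$ belonging to $\sigma$, with newform $f$. The trace of some point with CM by a field $K$ has infinite order in $A$. By the Gross--Zagier formula \cite[Theorem 1.2]{YZZ} we have $L'(f/K,1)\ne0$, so $L(f,s)$ vanishes to order at most $1$ at $s=1$. Therefore $\rk A(\Q)\le\dim A$ \cite{KL}, and $e_\sigma(J(\Q)\otimes C)$ is the line spanned by $e_\sigma c_\alpha$.

The logarithm is non-zero on this line. Otherwise, a point $P\in A(\Q)$ of infinite order would have its logarithm in the hyperplane $\ker\omega_\sigma$, which is defined over $\overline\Q$. By the $p$-adic analytic subgroup theorem \cite{FP}, a non-zero multiple of $P$ would lie in a proper algebraic subgroup of $A_{\overline\Q}$. But $\Z P$ is Zariski dense, since $A$ is $\Q$-simple.

It follows that each term of $\langle a,c_\alpha\rangle=\sum_\sigma\langle e_\sigma\Tr a,e_\sigma c_\alpha\rangle_\Q$ is a linear function of $\log\Tr a$, and hence of $\log a$.
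\end{proof}

\subsection{Functional transcendence}
Ax--Schanuel theorems were brought into Chabauty--Kim theory by Dogra \cite{Dog} and Hast \cite{Has}. We prove the case we need directly, by the method of Ax \cite{Ax}.

Let $\mathcal M$ be the fraction field of $C[[t_1,\dots,t_w]]$, with derivations $D_k=\partial/\partial t_k$. Let $\mathcal K_0\supset C$ be a subfield of transcendence degree $e\ge1$. Let $\mathcal H$ be the space of closed forms in $\Omega_{\mathcal K_0/C}$ modulo $d\mathcal K_0$. We say that a form \emph{vanishes formally} if its contraction with every $D_k$ is zero. Let $\beta_1,\dots,\beta_s\in\Omega_{\mathcal K_0/C}$ be closed, and let $b_a\in\mathcal M$ be such that $\varepsilon_a=db_a-\beta_a$ vanishes formally.

\begin{lemma}\label{L:Ax}\leavevmode
\begin{enumerate}
\item If $b_1,\dots,b_e\in C$, then $[\beta_1],\dots,[\beta_e]$ are linearly dependent in $\mathcal H$.
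\item For $1\le\nu\le e$, let $(m^\nu_{ab})$ be a matrix over $C$ with $\sum m^\nu_{ab}\beta_a\wedge\beta_b=0$ as a $2$-form, and let $\xi_\nu\in\Omega_{\mathcal K_0/C}$ be closed. Suppose that each $\theta_\nu=\sum m^\nu_{ab}b_a\beta_b+\xi_\nu$ vanishes formally. Then the $e$ elements $\sum m^\nu_{ab}[\beta_a]\wedge[\beta_b]$ of $\bigwedge^2\mathcal H$ are linearly dependent.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal K=\mathcal K_0(b_1,\dots,b_s)$, of transcendence degree $\tau$ over $C$. Call $\theta\in\Omega_{\mathcal K/C}$ \emph{horizontal} if $\theta$ and $d\theta$ vanish formally. Horizontal forms are killed by the Lie derivatives along the $D_k$. Applying these to a shortest $\mathcal M$-linear relation with one coefficient equal to $1$, we see that $C$-independent horizontal forms are $\mathcal M$-independent. They lie in a proper subspace of $\Omega_{\mathcal K/C}\otimes\mathcal M$, because some $D_k$ is non-zero on $\mathcal K_0$. So the space of horizontal forms has dimension at most $\tau-1$ over $C$.

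The $\varepsilon_a$ are closed and horizontal, and they satisfy the same $C$-linear relations as the $[\beta_a]$. Indeed, if $\sum c_a\beta_a=dg$ with $g\in\mathcal K_0$, then $\sum c_ab_a-g$ is constant, so $\sum c_a\varepsilon_a=0$. Conversely, if $\sum c_a\varepsilon_a=0$, then $\sum c_ab_a$ is algebraic over $\mathcal K_0$, and taking its trace shows that $\sum c_a\beta_a$ is exact. Let $r$ be the dimension of the span of the $\varepsilon_a$. Then $\tau\le e+r$.

If (1) failed, we would have $\tau\le e+(r-e)=r$, contradicting $r\le\tau-1$.

For (2), put $\theta'_\nu=\theta_\nu+\sum m^\nu_{ab}b_b\varepsilon_a$. Substituting $db_a=\varepsilon_a+\beta_a$ gives
\[
d\theta'_\nu=\sum m^\nu_{ab}(\beta_a\wedge\beta_b-\varepsilon_a\wedge\varepsilon_b)=-\sum m^\nu_{ab}\,\varepsilon_a\wedge\varepsilon_b ,
\]
so $\theta'_\nu$ is horizontal. As $e+r>\tau-1$, some non-trivial combination $\sum c_\nu\theta'_\nu$ lies in the span of the $\varepsilon_a$, and is therefore closed. Thus $\sum c_\nu m^\nu_{ab}\varepsilon_a\wedge\varepsilon_b=0$. A $C$-basis of the span of the $\varepsilon_a$ is $\mathcal K$-independent, so the same relation holds in $\bigwedge^2\mathcal H$.
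\end{proof}

\subsection{The criteria}

\begin{prop}\label{P:crit}\leavevmode
\begin{enumerate}
\item Let $\Lambda$ be a translate of a $\T$-stable subspace $\Lambda_0\subseteq M$. If $\log$ is injective on $e_\sigma\Lambda_0$ for more than $d^2$ values of $\sigma$, then $S(\Lambda)$ is finite.
\item Let $Y$ be as in \S\ref{S:heights}, of positive dimension. Suppose that $B=B_Y$ is stable under an order of $\T$, and that
\begin{equation}\label{hered}
\dim e_\sigma(B(\Q)\otimes C)\le\dim e_\sigma(\Lie B\otimes C)
\end{equation}
for at least $d^2+d$ values of $\sigma$. Then $Y(\Q_p)_2$ is not Zariski dense in $Y$.
\end{enumerate}
\end{prop}

\begin{proof}
Cover the compact set $X(F\otimes\Q_p)\subset X(C)^d$ by finitely many closed polydiscs on which all $u_\sigma(z_i)$ and $\lambda_\alpha(z_i)$ are convergent power series. The zero locus of a system of analytic equations on a polydisc has finitely many irreducible components. Let $W$ be a reduced component of positive dimension, with Zariski closure $V\subseteq X_C^d$. Completing at a general smooth point of $W$ embeds $\mathcal K_0=C(V)$ in a field $\mathcal M$ as above. If $\widetilde V$ is a resolution of $V$, then $H^1_{\mathrm{dR}}(\widetilde V)$ embeds in $\mathcal H$.

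(1) Let $\Sigma$ be the set of $\sigma$ in the hypothesis, and fix $\sigma_0\in\Sigma$. For $\sigma\in\Sigma$ and $a\in\Lambda$, the component $e_\sigma a$ is an affine function of $\log a$. By Lemma~\ref{L:CH}, for $\alpha=e_\sigma-e_{\sigma_0}$ we have $h_\alpha(a)=P_\sigma(\log a)$ on $\Lambda$, with $P_\sigma$ a polynomial of degree at most $2$.

Suppose that $S(\Lambda)$ is infinite. Then for some $\upsilon\in\Upsilon$, the equations
\[
\sum_i\lambda_{e_\sigma-e_{\sigma_0}}(z_i)+\upsilon(e_\sigma-e_{\sigma_0})=P_\sigma(\log\iota(z))\qquad(\sigma\in\Sigma)
\]
have a component $W$ of positive dimension. Let $I\ne\emptyset$ be the set of $i$ for which the projection $\mathrm{pr}_i\colon V\to X_C$ is non-constant. Differentiate the equations using \eqref{dlambda}. This gives forms as in Lemma~\ref{L:Ax}(2), where the $\beta_a$ are the $\mathrm{pr}_i^*\omega_\sigma$ and $\mathrm{pr}_i^*\eta_\sigma$, for $i\in I$ and all $\sigma$. The quadratic part of $P_\sigma$ contributes a symmetric matrix, and $\mathrm{pr}_i^*\eta_\sigma\wedge\mathrm{pr}_i^*\omega_\sigma=0$ because $X$ is a curve. So the condition on $2$-forms holds. The resulting element of $\bigwedge^2\mathcal H$ is $\Omega_\sigma-\Omega_{\sigma_0}$, where
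\[
\Omega_\sigma=\sum_{i\in I}\mathrm{pr}_i^*[\eta_\sigma]\wedge\mathrm{pr}_i^*[\omega_\sigma]\in\textstyle\bigwedge^2H^1_{\mathrm{dR}}(\widetilde V).
\]
By the lemma, the $\Omega_\sigma$ with $\sigma\in\Sigma$ span a space of dimension at most $\dim V\le d$.

Identify $C$ with $\mathbf C$. Since $\T$ is totally real, the $\sigma$-eigenspace of $H^1(X)$ has basis $\omega_\sigma,\overline\omega_\sigma$. So $\Omega_\sigma$ is a non-zero multiple of the positive semidefinite Hermitian tensor $\sum_{i\in I}\overline{\mathrm{pr}_i^*\omega_\sigma}\otimes\mathrm{pr}_i^*\omega_\sigma$. Viewed as a map $H^{0,1}(\widetilde V)^*\to H^{1,0}(\widetilde V)$, its image is the span of the $\mathrm{pr}_i^*\omega_\sigma$, which has dimension at most $d$. Hence all these images, for $\sigma\in\Sigma$, lie in one space of dimension at most $d^2$. But for fixed $i\in I$ the forms $\mathrm{pr}_i^*\omega_\sigma$ are linearly independent, and $\#\Sigma>d^2$. This is a contradiction.

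(2) Suppose that $Y(\Q_p)_2$ is dense, and let $e=\dim Y$. Consider the maps
\[
\log\colon e_\sigma(B(\Q)\otimes C)\to e_\sigma(\Lie B\otimes C).
\]
If one is not surjective, then some non-zero invariant differential on $B_C$ in the $\sigma$-eigenspace has an integral that is constant on $Y(\Q_p)_2$. Suppose that this happens for $e$ values of $\sigma$. By density, these $e$ equations on $Y$ have a component $W$ with Zariski closure $Y_C$. The pullbacks of the $e$ differentials are regular on a resolution of $Y$, and linearly independent because $Y$ generates $B$. This contradicts Lemma~\ref{L:Ax}(1).

So the map is surjective with at most $d-1$ exceptions. By \eqref{hered}, it is injective for at least $d^2+1$ values of $\sigma$. Then $S(\Lambda_Y)$ is finite by (1), which contradicts density.
\end{proof}

\section{On Mordell--Weil groups of non-split Cartan Jacobians}\label{S:MW}

\subsection{An Eisenstein cocycle}\label{S:Eis}
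Fix a prime $\ell$ and an integer $m\ge2$. Let $\Gamma=\mathrm{PSL}_2(\Z)$ and
\[
W=\Sym^{2m-2}(\Z_\ell x\oplus\Z_\ell y)\otimes{\det}^{1-m},
\]
a representation of $\mathrm{PGL}_2(\Z_\ell)$. Let $S=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ and $T=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. The coefficient $\mathrm{cf}(w)$ of $y^{2m-2}$ in $w\in W$ is $T$-invariant, so there is a map
\[
\partial\colon H^1(\Gamma,W)\to\Z_\ell,\qquad c\mapsto\mathrm{cf}(c(T)).
\]
The group $\Gamma$ is the free product of the groups of orders $2$ and $3$ generated by $S$ and $S^{-1}T$. Hence there is a cocycle $c_0$ with $c_0(S)=(1-S)y^{2m-2}$ and $c_0(S^{-1}T)=0$, and it satisfies $\partial c_0=1$.

For a prime $q\ne\ell$, the element $T$ has two orbits on the cosets defining $T_q$, represented by $\mathrm{diag}(q,1)$ and $\mathrm{diag}(1,q)$. They contribute $q^m\partial c$ and $q^{1-m}\partial c$ to $\partial(T_qc)$. Thus
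\begin{equation}\label{Eis}
\partial\circ T_q=(q^m+q^{1-m})\,\partial ,
\end{equation}
and the same holds modulo $\ell$.

The norm form of $\Z_{\ell^2}$ gives a primitive vector $Q\in\Sym^2\otimes\det^{-1}$ on which $H$ acts by signs. So when $m$ is odd, $Q^{m-1}\in W$ is $H$-invariant and non-zero modulo $\ell$.

\subsection{From the cocycle to a newform}
Take $\ell=N\ge2m+3$. We pass to weight $2$ in the manner of Ash and Stevens \cite{AS}. Let $K$ be the completion of the maximal unramified extension of $\Q_N$, and let $L=K(N^{1/(N+1)})$.

\begin{prop}\label{P:form}
There are a newform $f$ of weight $2$, level $N^2$ and trivial character, with Hecke field $E$, and a prime $\mathfrak N\mid N$ of $E$, such that:
\begin{enumerate}
\item $a_q(f)\equiv q^m+q^{1-m}\pmod{\mathfrak N}$ for all primes $q\ne N$;
\item $A_f$ has good reduction over $L$;
\item $[E:\Q]\ge\frac12\varphi((N+1)/\gcd(m,N+1))$;
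\item if $m$ is odd, $A_f$ is a factor of the Jacobian of $X_{\ns}^+(N)$.
\end{enumerate}
\end{prop}

\begin{proof}
Work over a large finite extension of $\Q_N$. Let $\Theta$ be the cuspidal representation of $\mathrm{PGL}_2(\F_N)$ whose character at a regular element of the non-split torus is $-\zeta^m-\zeta^{-m}$, where $\zeta\in\mu_{N+1}$ lifts the ratio of the eigenvalues. Comparing Brauer characters shows that its reduction has the two constituents
\[
\overline W=\Sym^{2m-2}\otimes{\det}^{1-m}\quad\text{and}\quad\Sym^{N-1-2m}\otimes{\det}^m.
\]
The image of a non-zero map to $\Theta$ from the projective cover of $\overline W$ is a lattice $\Theta^\circ$ that surjects onto $\overline W$.

Integer matrices of determinant prime to $N$ act on $\Theta^\circ$ by reduction, so the $T_q$ act on $H^1(\Gamma,\Theta^\circ)$. This module is torsion-free, as neither constituent has $\Gamma$-invariants. It surjects onto $H^1(\Gamma,\overline W)$, because $H^2(\Gamma,-)$ vanishes on $\Z[1/6]$-modules. By \eqref{Eis} and the Deligne--Serre lifting lemma, $H^1(\Gamma,\Theta)$ contains a system of eigenvalues satisfying (1).

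Since $\Theta$ has no $T$-invariant vector, this cohomology is parabolic. By Eichler--Shimura, the system belongs to a cuspidal automorphic representation $\pi$ of weight $2$ and trivial central character, unramified outside $N$, such that $\pi_N$ contains $\Theta$. So $\pi_N$ is supercuspidal of depth zero and conductor $N^2$. Let $f$ be the newform of $\pi$.

By local-global compatibility \cite{Car}, inertia at $N$ acts on the prime-to-$N$ Tate modules of $A_f$ through a group of order dividing $N+1$. This gives (2). An automorphism of $\mathbf C$ that fixes $f$ fixes $\pi_N$, and hence the character of $\Theta$. So $E$ contains all $\zeta^m+\zeta^{-m}$, which gives (3). If $m$ is odd, then $\overline W^H\ne0$. The image of $H$ in $\mathrm{PGL}_2(\F_N)$ has order prime to $N$, so $\Theta^H\ne0$. This gives (4).
\end{proof}

We define $A_{N,m}$ to be an abelian variety isogenous to $A_f$ on which $O_E$ acts.

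\subsection{Local computations above $N$}
The two characters in the reduction of $f$ are $\omega^m$ and $\omega^{1-m}$, where $\omega$ is the mod $N$ cyclotomic character. Only the first has cohomology controlled by $K$-theory. The next lemma removes the second from the descent.

\begin{lemma}\label{L:local}
Let $\phi\colon A_1\to A_2$ be an isogeny of abelian varieties over $K$ with kernel $\F_N(1-m)$. If $A_1$ has good reduction over $L$, then $\phi\colon A_1(K)\to A_2(K)$ is surjective.
\end{lemma}

\begin{proof}
Normalise $v(N)=1$. Over $O_L$, the map $\phi$ extends to an isogeny of abelian schemes. By Oort--Tate \cite{OT}, its kernel is $G=\mathrm{Spec}\,O_L[t]/(t^N-at)$, with $v(a)=b/(N+1)$ and $0\le b\le N+1$. The Galois group of $L$ acts on the points of $G$ by $\theta^b$, where $\theta$ is its fundamental character of order $N-1$. On this group $\omega=\theta^{N+1}=\theta^2$. So $b\equiv2-2m\pmod{N-1}$. Since $2\le m\le(N-3)/2$, this forces $b=N+1-2m$. The non-zero points of $G$ therefore have
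\begin{equation}\label{vt}
v(t)=\frac1{N-1}\Bigl(1-\frac{2m}{N+1}\Bigr).
\end{equation}

Suppose that a point of $A_2(K)$ has no preimage over $K$, and let $P$ be a geometric preimage. Then $K(P)/K$ is totally ramified of degree $N$. Let $\varpi$ be a uniformiser of $K(P)$. The field $K(P,\mu_N)=K(\varpi^{1/(N-1)})$ is Galois over $K$. Its wild inertia group has order $N$, and conjugation acts on that group by $\omega^{1-m}$. If $i\ge1$ is its break in the lower numbering, then conjugation also acts by $\omega^i$ \cite[IV, \S2, Proposition 9]{Ser}. Hence $i\ge N-m$.

Let $s$ be an element of the wild inertia group of $K$ that moves $P$. For $k$ prime to $N$, the ratio $s(\varpi^{1/k})/\varpi^{1/k}$ is a principal unit, so its distance from $1$ does not depend on $k$. Taking $k=N-1$ shows that this distance has valuation $i/(N(N-1))$. Now $\varpi'=\varpi^{1/(N+1)}$ is a uniformiser of $L(P)$, and we obtain
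\begin{equation}\label{vs}
v(s\varpi'-\varpi')>\frac{i}{N(N-1)}\ge\frac1{N-1}\Bigl(1-\frac mN\Bigr).
\end{equation}
The point $P$ extends to a point of the abelian scheme over $O_{L(P)}=O_L[\varpi']$, and $s$ fixes $L$. So the non-zero point $sP-P$ of $G$ vanishes modulo $s\varpi'-\varpi'$. Comparing \eqref{vt} with \eqref{vs} gives $2m/(N+1)<m/N$, which is false.
\end{proof}

\subsection{The descent}
By Borel \cite{Bor}, $K_{2m-1}(F)$ has rank $r_1+r_2$ for odd $m$ and $r_2$ for even $m$. If $F/\Q$ is Galois, the Borel regulator embeds $K_{2m-1}(F)\otimes\mathbf C$ in the regular representation.

\begin{prop}\label{P:descent}
Let $A=A_{N,m}$, and suppose that $N\nmid\disc(F)\cdot\#K_{2m-2}(O_F)$. Let $\Delta$ be a group of automorphisms of $F$ of order prime to $N$. Then $A(F)\otimes\Q$ embeds in $K_{2m-1}(F)\otimes E$ as an $E[\Delta]$-module.
\end{prop}

\begin{proof}
Write $H^i(-)$ for the cohomology of the Galois group of the maximal extension of $F$ unramified outside $N\infty$. By Soul\'e \cite{Sou}, since $N>m$, the Chern class maps $K_{2m-i}(O_F)\otimes\Z_N\to H^i(\Z_N(m))$ are surjective for $i=1,2$. Hence $H^2(\Z_N(m))=0$, so $H^2(\F_N(m))=0$ and $H^1(\F_N(m))=H^1(\Z_N(m))/N$. The group $H^1(\Z_N(m))$ is torsion-free, because $\omega^m$ is non-trivial over $F$. Thus $H^1(\F_N(m))$ is a quotient of $(K_{2m-1}(F)/\mathrm{tors})\otimes\F_N$.

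Let $\kappa=O_E/\mathfrak N$. By Proposition~\ref{P:form}(1), the constituents of $A[\mathfrak N]$ are $\kappa(m)$ and $\kappa(1-m)$. So $A\to A/A[\mathfrak N]=A\otimes\mathfrak N^{-1}$ is a composite, in some order, of two $O_E$-linear isogenies $\phi_+$ and $\phi_-$ over $\Q$, with kernels $\kappa(m)$ and $\kappa(1-m)$. As $A$ has good reduction outside $N$, their cokernels on $F$-points embed in $H^1(\kappa(m))$ and $H^1(\kappa(1-m))$.

We claim that $\phi_-$ is surjective on $F$-points. The image of a Kummer class under an $\F_N$-linear surjection $\kappa\to\F_N$ is a Kummer class for an isogeny with kernel $\F_N(1-m)$. Since $N$ is unramified in $F$, Lemma~\ref{L:local} shows that this class vanishes on inertia at each prime above $N$. Inertia has no invariants on $\F_N(1-m)$, so the class vanishes on the decomposition group. By Poitou--Tate duality, the locally trivial classes in $H^1(\F_N(1-m))$ are dual to a subgroup of $H^2(\F_N(m))=0$. This proves the claim.

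The cokernel of the composite is isomorphic to $A(F)/\mathfrak N$. This is therefore a subquotient of the $\kappa[\Delta]$-module $(K_{2m-1}(F)/\mathrm{tors})\otimes\kappa$, and so is $(A(F)/\mathrm{tors})/\mathfrak N$. As $N\nmid\#\Delta$, the resulting inequalities between multiplicities lift to characteristic zero.
\end{proof}

\subsection{Towers of prime power level}
Now let $\ell$ be any prime, and let $X_k=X_{\ns}^+(\ell^k)$. We show that an Eisenstein series is a limit of the cusp forms in this tower, and then transfer the vanishing of $H^2$ from it to them. Fix an odd $m\ge3$. Let $\mathcal R$ be the polynomial ring over $\Z_\ell$ on the $T_q$ with $q\ne\ell$, and define $\epsilon\colon\mathcal R\to\Z_\ell$ by $\epsilon(T_q)=q^m+q^{1-m}$.

\begin{lemma}\label{L:limit}
There is a constant $k_0$, independent of $k$, such that $\ell^{k-k_0}\mid\epsilon(t)$ whenever $k\ge k_0$ and $t\in\mathcal R$ annihilates $H^1(X_k(\mathbf C),\Z_\ell)$.
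\end{lemma}

\begin{proof}
Let $k\ge2$, and let $\Gamma_k\subset\Gamma$ be the congruence subgroup of $X_k$. The representation $W\otimes\Q_\ell$ is self-dual, so by \S\ref{S:Eis} there is a non-zero $H$-invariant functional $\mu\colon W\to\Z_\ell$. Restriction followed by $\mu$ gives a map
\[
\Phi\colon H^1(\Gamma,W)\to\mathrm{Hom}(\Gamma_k,\Z/\ell^k).
\]
It commutes with $T_q$, because the coset representatives for $T_q$ can be chosen congruent to elements of $H$ modulo $\ell^k$.

Every parabolic element of $\Gamma_k$ has the form $u^{\ell^k}$ with $u\in\Gamma$ parabolic. Indeed, $\F_{\ell^2}$ has no non-zero nilpotents, and the elements of $H\setminus\Z_{\ell^2}^\times$ have trace zero. For a cocycle $c$ we have
\[
c(u^{\ell^k})=\sum_{i=1}^{2m-1}\binom{\ell^k}{i}(u-1)^{i-1}c(u).
\]
So, with $b=6\cdot(2m-1)!$, the homomorphism $\Phi(bc_0)$ kills all parabolic and elliptic elements. It thus lies in $H^1(X_k(\mathbf C),\Z_\ell)/\ell^k$, and is annihilated by $t$.

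Let $c$ be a cocycle representing $tbc_0$. Then $\Phi(c)=0$, and $\partial c=b\,\epsilon(t)$ by \eqref{Eis}. For $\gamma\in\Gamma(\ell^k)$ and $g\in\Gamma$ we have $c(g\gamma g^{-1})\equiv g\,c(\gamma)$, so $\mu(g\,c(\gamma))\equiv0\pmod{\ell^k}$. By irreducibility, the functionals $\mu\circ g$ span a sublattice of finite index in the dual of $W$. Hence $c(\gamma)\in\ell^{k-k_1}W$, with $k_1$ independent of $k$.

Put $a=1+\ell$, and choose $g\in\mathrm{SL}_2(\Z)$ congruent to $\mathrm{diag}(a,a^{-1})$ modulo $\ell^k$. Then $gT=\gamma T^{a^2}g$ with $\gamma\in\Gamma(\ell^k)$. Evaluating $c$ on both sides and applying $\mathrm{cf}$ gives
\[
(a^{2-2m}-a^2)\,\partial c\equiv\mathrm{cf}(c(\gamma))\pmod{\ell^k}.
\]
The factor $b(a^{2-2m}-a^2)$ is non-zero and independent of $k$, so the lemma follows.
\end{proof}

\begin{prop}\label{P:tower}
Let $p=\ell$, and let $F$ be any number field. For $X=X_k$, the number of $\sigma$ such that $\log$ is injective on $e_\sigma M$ tends to infinity with $k$.
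\end{prop}

\begin{proof}
We may enlarge $F$ so that it contains $\mu_{2\ell}$. Let $G$ be the Galois group of its maximal extension unramified outside $\ell$. The weak Leopoldt conjecture for the cyclotomic $\Z_\ell$-extension is a theorem of Iwasawa. It implies that $H^2(G,\Q_\ell(i))=0$ for all but finitely many $i\in\Z$ \cite{Sch}. Choose $m\ge3$ odd such that this holds for $i=m$ and $i=1-m$.

Let $\mathcal F$ be the set of systems of eigenvalues $f\colon\mathcal R\to\overline\Z_\ell$ that occur in some $X_k$ and are congruent to $\epsilon$ modulo the maximal ideal. Let $(\rho_f,V_f)$ be the Galois representation of $f$. Let $\widehat\T$ be the closure of the image of $\mathcal R$ in $\prod_{f\in\mathcal F}f(\mathcal R)$. This is the inverse limit of the Eisenstein local factors of the Hecke algebras of the $X_k$. By Lemma~\ref{L:limit}, $\epsilon$ extends to a continuous homomorphism $\widehat\T\to\Z_\ell$. By Chebotarev, $(\Tr\rho_f(g))_f$ lies in $\widehat\T$ for all $g\in G$, and $\epsilon$ maps it to $\chi^m(g)+\chi^{1-m}(g)$, where $\chi$ is the $\ell$-adic cyclotomic character.

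The representations $V_f$, $\chi^m$ and $\chi^{1-m}$ of $G$ have pro-$\ell$ image. So they and their cocycles factor through the maximal pro-$\ell$ quotient $\mathcal G$ of $G$. Choose topological generators $g_1,\dots,g_s$ of $\mathcal G$. Let $\Omega=\Z_\ell[[\mathcal G]]$, and let $\mathcal N\subset\Omega^s$ be the module of relations $\sum r_i(g_i-1)=0$. For any of these representations $V$, the space $Z^1(G,V)$ is the subspace of $V^s$ annihilated by $\mathcal N$. Tate's Euler characteristic formula gives
\begin{equation}\label{Euler}
\dim Z^1(G,V)=(r_2+1)\dim V+\dim H^2(G,V).
\end{equation}

Thus $\mathcal N$ has rank $s'=s-r_2-1$ under both $\chi^m$ and $\chi^{1-m}$. Taking general $\Z_\ell$-linear combinations, we find an $s'\times s$ matrix with rows in $\mathcal N$, and an $s\times s'$ matrix over $\Z_\ell$, whose product $\Xi$ has non-zero determinant under both characters. By Newton's identities, $\delta_f=(2s')!\,\det\rho_f(\Xi)$ is a universal integer polynomial in the traces of the powers of $\rho_f(\Xi)$. So $\delta=(\delta_f)_f$ lies in $\widehat\T$, and
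\[
\epsilon(\delta)=(2s')!\,\det\chi^m(\Xi)\,\det\chi^{1-m}(\Xi)\ne0.
\]
If $\delta_f\ne0$, then $\dim Z^1(G,V_f)\le2(r_2+1)$, so $H^2(G,V_f)=0$ by \eqref{Euler}.

There are infinitely many such $f$. Otherwise, fix $q\ne\ell$ and choose a monic $P\in\Z[x]$ that vanishes at $f(T_q)$ for each of them. Then $\delta P(T_q)=0$ in $\widehat\T$. But $\epsilon(\delta P(T_q))\ne0$, since $q^m+q^{1-m}$ is not an algebraic integer.

For such an $f$, Poitou--Tate duality and $V_f\cong V_f^*(1)$ show that $H^1(G,V_f)$ injects into $\bigoplus_{v\mid\ell}H^1(F_v,V_f)$. The Kummer map embeds the $f$-part of the Mordell--Weil group in the source, and elements with zero logarithm map to zero in the target. So $\log$ is injective on the $f$-part. Finally, $f$ occurs in $X_k$ for all large $k$.
\end{proof}

\subsection{Finishing the proofs of Theorems~\ref{T:rank}--\ref{T:CM}}
Theorem~\ref{T:rank} follows from Propositions~\ref{P:form} and~\ref{P:descent}, with $\Delta=1$. Theorem~\ref{T:tower} follows from Propositions~\ref{P:tower} and~\ref{P:crit}(1), with $\Lambda=M$.

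\begin{proof}[Proof of Theorem~\ref{T:QC}]
Let $\Delta=\Gal(\widetilde F/\Q)$. Its action on $\End_{\widetilde F}(J)$ is unramified outside $N$ by good reduction, and at $N$ by hypothesis. So the action is trivial, and $\End_\Q(\Res_{\widetilde F/\Q}J)\otimes\Q=\T[\Delta]$.

View $B=B_Y$ inside $\Res_{\widetilde F/\Q}J$. Up to isogeny it is the image of an idempotent $\pi\in\T[\Delta]$. As $\T$ is central, $B$ is stable under an order of $\T$. The two spaces in \eqref{hered} are the images of $\sigma(\pi)\in C[\Delta]$ on $e_\sigma(J(\widetilde F)\otimes C)$ and on the regular representation. If $\sigma$ belongs to the factor $A_{N,3}$, the first of these modules embeds in the second, by Proposition~\ref{P:descent} and Borel's theorem. So \eqref{hered} holds for at least $\dim A_{N,3}\ge d^2+d$ values of $\sigma$, and Proposition~\ref{P:crit}(2) applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:CM}]
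The groups $K_5(F)$ and $K_5(F^+)$ have the same rank. By Proposition~\ref{P:descent}, complex conjugation therefore acts trivially on $A(F)\otimes\Q$, where $A=A_{N,3}$. Counting points over two residue fields of different characteristics gives an integer $t>0$ that kills the torsion of $A(F)$. Let $\psi\colon X\to A$ be the composite of $\iota$, a surjection $J\to A$ over $\Q$, and multiplication by $t$. Then $\psi(x)=\psi(\bar x)$ for all $x\in X(F)$.

The curve $\psi(X)$ generates $A$, so its geometric genus is at least $59$. By Proposition~\ref{P:birat}, $\psi$ is birational onto its image. Hence every $x$ with $x\ne\bar x$ lies above one of the finitely many singular points of $\psi(X)$. This finite set can be computed from equations for $X$ and its Hecke correspondences. One need not identify $A$: it is enough to do this for every simple factor of $J$ of dimension at least $59$.
\end{proof}

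\subsection{Limitations and related work}\label{S:limits}
We do not show that the finite sets in Theorems~\ref{T:QC} and~\ref{T:tower} consist of rational points, nor that the points in Theorem~\ref{T:CM} are CM. In Theorem~\ref{T:QC}, one round suffices if $\log$ is injective on $A_{N,3}(F)\otimes\Q_p$, by Proposition~\ref{P:crit}(1). This Leopoldt-type property is implied by Assumption~1 of \cite{BBHJM}. We do not prove it at prime level, and the further rounds are what allow us to do without it.

Eisenstein descent is due to Mazur \cite{Maz}. It was carried out at level $N^2$, for other Eisenstein ideals, by Gross and Lubin \cite{GL} and by Ren \cite{Ren}. The closest precedent for Proposition~\ref{P:descent} is Gross's descent on $\Q$-curves with CM by $\Q(\sqrt{-N})$ \cite{Gro}, which involves the characters above with $m=(N+1)/4$. The point here is that $m$ stays fixed as $N$ grows, so that one finite group governs the descent for all $N$. The use of weak Leopoldt in Proposition~\ref{P:tower} is in the spirit of \cite{CK,Zeh}.

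\appendix
\section{Quotients of $X_{\ns}^+(N)$}

The first step below adapts an argument used to study automorphisms of modular curves \cite{KM,DLM}.

\begin{prop}\label{P:birat}
Let $N\ge11$ be prime, and let $X=X_{\ns}^+(N)$. Every non-constant $\Q$-morphism $\phi\colon X\to X'$ to a smooth projective curve of genus at least $59$ is an isomorphism.
\end{prop}

\begin{proof}
Let $g$ be the genus of $X$. By Riemann--Hurwitz, $\nu=\deg\phi\le(g-1)/58$. The correspondence $R=\phi^*\phi_*$ commutes with $T_2$ on $J$, because $\T$ is commutative. So for $x,y\in X(\mathbf C)$, the effective divisors $RT_2x+T_2Ry$ and $T_2Rx+RT_2y$ are linearly equivalent. Their degree $6\nu$ is less than $\frac{21}{200}(g-1)$, which is a lower bound for the gonality of $X$ \cite{Abr}. Hence they are equal. Taking $y$ general gives $RT_2x=T_2Rx$.

For non-cuspidal $x$, the measures $3^{-i}T_2^ix$ converge to the hyperbolic probability measure $\mu$ \cite{COU}. Applying $R$, with $x$ general, gives $\phi^*\phi_*\mu=\nu\mu$. Thus $\mu$ is pulled back from $X'$. Local branches of $R$ therefore preserve hyperbolic area, and being holomorphic they are isometries. By analytic continuation, the group $\Gamma'\subset\mathrm{PSL}_2(\mathbf R)$ preserving the map from the upper half plane to $X'$ contains the group $\Gamma_X$ of $X$ with index $\nu$.

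The group $\Gamma'$ lies in the commensurator $\mathrm{PGL}_2^+(\Q)$. For each prime $q$ it has a finite orbit on the Bruhat--Tits tree, so it fixes a point. Since $\Gamma_X$ preserves no line in $\F_q^2$, this point is the standard vertex. Hence $\Gamma'\subseteq\mathrm{PSL}_2(\Z)$. The image of $\Gamma_X$ in $\mathrm{PSL}_2(\F_N)$ is dihedral of order $N+1$, and is maximal for $N\ge11$ by Dickson's classification. As $X'$ has positive genus, $\Gamma'=\Gamma_X$ and $\nu=1$.
\end{proof}

\end{document}
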